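\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\XXX}{\mathcal{X}}
\newcommand{\ZZZ}{\mathcal{Z}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\NR}{\operatorname{NR}}
\newcommand\mat[4]{\bigl(\begin{smallmatrix} #1&#2\\ #3&#4
  \end{smallmatrix}\bigr)}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem*{defi}{Definition}
\newtheorem{remk}[theo]{Remark}

\begin{document}

\title{The polygonal Lorentz gas: U-turns, bigons, recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study periodic Lorentz gases with polygonal scatterers.  For rational
polygons whose reflection group contains $-1$, and which can be pulled
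apart, we prove recurrence in almost every direction for typical lattices
and positions.  When the sides are horizontal and vertical, we prove it
for every table with finite horizon, and for every table with one
scatterer per period.  These results come from a criterion for abelian
covers of half-translation surfaces.
\end{abstract}

\keywords{Billiards, Lorentz gas, recurrence, half-translation surfaces}
\subjclass[2020]{37C83, 37A40, 32G15}

\maketitle

\section{Introduction}

In 1905 Lorentz modelled the electrons of a metal by point particles
bouncing among fixed scatterers \cite{Lo}.  Suppose that the scatterers
are smooth, dispersing, and placed periodically in the plane so that free
flights are bounded.  Then almost every particle keeps coming back, as
Conze \cite{Co} and Schmidt \cite{Sc} deduced from the central limit
theorem.

The subject of this paper is the same question for polygonal scatterers,
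raised by Conze and Gutkin \cite{CoGu}.  The argument above is no longer
available: already for rectangles the displacement is of order $t^{2/3}$
\cite{DHL}.  The known approach relies on symmetric scatterers.  For
rectangles on the square lattice, recurrence was proved by Hubert,
Leli\`evre and Troubetzkoy \cite{HLT} for a dense set of sizes, then by
Avila and Hubert \cite{AvHu} for all sizes.  Pardo \cite{Pa} extended the
method to right-angled scatterers with two axes of symmetry.  Fr\k{a}czek
and Hubert \cite{FrHu} treated rectangles on the lattices
$(1,\tau)\Z+(0,1)\Z$, and on almost every lattice.  They left open the
case of an arbitrary lattice, and pointed to a classification of orbit
closures as a step towards it.  We assume no symmetry, and we do not
determine any orbit closure.  (See \cite{Orb} and \cite{Erg} for recent
work on orbit closures of polygons with holes, and on ergodicity of
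abelian covers.)

\subsection{Statement of results}

Consider a family of pairwise disjoint closed polygons in the plane, the
\emph{scatterers}, which is invariant under a lattice $\Lambda$ and
consists of $k\geq1$ orbits.  The \emph{table} $T$ is the closure of their
complement.  Let $G\subset O(2)$ be the group generated by the linear
parts of the reflections in the sides.  We say that $T$ is \emph{even} if
$G$ is finite and contains $-1$.  For $k=1$ this means that the angles are
rational multiples of $\pi$ with even least common denominator.  Rational
right triangles and regular octagons are examples.

If $G$ is finite, the billiard flow in direction $\theta$ acts on
$T\times G\theta$ and preserves area.  It is called \emph{recurrent} if
almost every point visits each of its neighborhoods at arbitrarily large
times.  We write $\NR(T)$ for the set of directions in which this fails,
and $\dim$ for Hausdorff dimension.  Thus $\dim\NR(T)<1$ implies
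recurrence in almost every direction.

Fix polygons $O_1,\dots,O_k$.  A \emph{configuration} is a point
$(\lambda,w,x_1,\dots,x_k)$ of $(\R^2)^{k+2}$ such that $(\lambda,w)$ is a
positive basis and the polygons $O_j+x_j+p\lambda+qw$, with $p,q\in\Z$,
are pairwise disjoint.  Enclose each $O_j$ in a disk, and call a
configuration \emph{sparse} if the translates of these disks are disjoint.
The sparse configurations lie in one connected component $\XXX$ of the
space of configurations.  If the $O_j$ are convex, or just star-shaped,
then $\XXX$ is the whole space (see \S\ref{sec:configurations}).

\begin{theo}
\label{typical}
Let $O_1,\dots,O_k$ be polygons whose group $G$ is finite and contains
$-1$.  There is a closed set $\ZZZ\subset\XXX$, locally contained in a
finite union of hyperplanes, such that $\dim\NR(T)<1$ for every table $T$
with configuration in $\XXX\setminus\ZZZ$.
\end{theo}

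A table is \emph{right-angled} if its sides are horizontal or vertical.
A side \emph{borders a corridor} if the parallel lines which pass close
enough to it, on the side of the table, miss all the scatterers.

\begin{theo}
\label{right-angled}
If some side of a right-angled table $T$ does not border a corridor, then
$\dim\NR(T)<1$.  This applies in each of the following cases:
\begin{itemize}
\item $T$ has finite horizon, that is, every line meets a scatterer;
\item $\Lambda$ has no nonzero horizontal vector, or no nonzero vertical
vector;
\item some scatterer is not a rectangle.
\end{itemize}
\end{theo}

Together with \cite{FrHu}, this gives a positive answer to the question of
Fr\k{a}czek and Hubert, for scatterers of any shape:

\begin{coro}
\label{one-scatterer}
On every right-angled table with one scatterer per period, the billiard
flow is recurrent in almost every direction.
\end{coro}

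An even table unfolds to a $\Z^2$-cover of a compact half-translation
surface, and both theorems follow from a statement about such surfaces.
By an \emph{abelian cover} we mean an unbranched regular cover with
abelian deck group.

\begin{defi}
A \emph{bigon} on a half-translation surface $Q$ is a pair of non-parallel
straight segments $\gamma,\gamma'$ of positive length, which avoid the
cone points, and have the same initial point and the same final point.
The segments may cross and overlap themselves.  The bigon is \emph{null}
if $\gamma-\gamma'=0$ in $H_1(Q,\Z)$.
\end{defi}

\begin{theo}
\label{criterion}
Let $Q$ be a compact half-translation surface.
\begin{itemize}
\item If $Q$ has a null bigon, then, outside a set of directions of
Hausdorff dimension less than $1$, the linear flow is recurrent on every
abelian cover of $Q$.
\item Otherwise no regular trajectory of the maximal abelian cover of $Q$
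is recurrent, in any direction.
\end{itemize}
\end{theo}

\begin{remk}
Since all abelian covers are allowed, Theorems \ref{typical} and
\ref{right-angled} also hold on the maximal abelian cover of $T/\Lambda$,
which has rank $k+1$.  This cover records the position of the particle
and its winding around each orbit of scatterers.
\end{remk}

\begin{remk}
We prove nothing about tables which are not even, and we do not know
whether $\ZZZ$ can be taken empty.  The right-angled tables not covered by
Theorem \ref{right-angled} and Corollary \ref{one-scatterer} consist of
$k\geq2$ orbits of rectangles, all of whose sides border corridors.  For
these we only have the partial result of Remark \ref{remk:aligned}.
\end{remk}

\subsection{Reader's guide}

The starting point is an idea of \cite{HLT}.  A trajectory which hits a
side at a point of symmetry has two halves which are mirror images, so
their displacements cancel in part.  Two such cancellations close the
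trajectory.  Recurrence then follows by approximating almost every
direction by directions of closed trajectories.  Avila and Hubert
\cite{AvHu} recast this in terms of a cylinder with a suitable homology
class, and obtained the approximation from the theorem of Chaika and
Eskin \cite{ChEs}.

We keep the approximation step, but replace the closed trajectory by a
null bigon (Section \ref{sec:criterion}).  The gain is that one
cancellation is now enough, and that the symmetry need only hold inside
one cylinder.  A segment which turns once around a cylinder, leaves it,
and turns once around it the other way, is homologous to a segment which
does not turn at all.  This proves Theorem \ref{right-angled} (Section
\ref{sec:right-angled}).  For Theorem \ref{typical} we produce such a
segment for one sparse configuration, after stretching a cylinder (Section
\ref{sec:typical}).  We pass from one configuration to almost all of them
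with the finiteness theorem of Eskin, Mirzakhani and Mohammadi, in the
spirit of \cite{MiWr}.

\section{Background}

\subsection{Half-translation surfaces}

General references are \cite{MaTa} and \cite{Zo}.  A
\emph{half-translation surface} $Q$ has charts with transition maps
$z\mapsto\pm z+c$, away from cone points whose angles are multiples of
$\pi$.  Its \emph{orientation cover} $S$ is a translation surface with an
involution $\iota$ of derivative $-1$, and $Q=S/\iota$.  The surface $S$
is connected unless $Q$ is itself a translation surface.  The \emph{linear
flow} of $Q$ in direction $\theta$ is the flow on the unit vectors
parallel to $\theta$, which is the usual linear flow on $S$.  A trajectory
is \emph{regular} if it meets no cone point.

A \emph{cylinder} is a maximal open annulus of parallel closed geodesics
avoiding the cone points.  Its \emph{modulus} is its height divided by its
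circumference.  A cylinder of $Q$ lifts to two disjoint annuli in $S$,
exchanged by $\iota$.

The group $\GL_2^+(\R)$ acts on each stratum of compact half-translation
surfaces.  We put $g_t=\mat{e^t}{0}{0}{e^{-t}}$, and denote by $r_\theta$
the rotation taking the direction $\theta$ to the vertical.

\subsection{Orbit closures}

We use the following results.  The references state them for translation
surfaces.  As usual, they carry over to half-translation surfaces through
the map $Q\mapsto S$, which is proper, finite-to-one, equivariant, and
linear in period coordinates.

\begin{enumerate}
\item[(A)] (Eskin--Mirzakhani \cite{EsMi}, Eskin--Mirzakhani--Mohammadi
\cite{EMM}.)  A closed $\GL_2^+(\R)$-invariant subset of a stratum is, in
local period coordinates, a finite union of complex linear subspaces.  An
$\SL_2(\R)$-orbit closure carries an invariant probability measure of full
support, its affine measure, which is ergodic for $g_t$.

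\item[(B)] (Wright \cite{Wr}.)  Apply a shear $\mat{1}{t}{0}{1}$ to all
the horizontal cylinders of $Q$, leaving the rest of $Q$ unchanged.  The
resulting surface belongs to the orbit closure of $Q$.

\item[(C)] (Al-Saqban et al.\ \cite{AAE}, refining \cite{ChEs}.)  Let $f$
be a bounded continuous function on the $\SL_2(\R)$-orbit closure of $S$,
let $\nu$ be the affine measure, and let $\varepsilon>0$.  The set of
$\theta$ such that
\[
\limsup_{L\to\infty}\Bigl|\frac1L\int_0^L f(g_tr_\theta S)\,dt
-\int f\,d\nu\Bigr|\geq\varepsilon
\]
has Hausdorff dimension less than $1$.

\item[(D)] (Masur \cite{Ma}.)  If $g_tr_\theta S$ visits a compact subset
of the stratum at arbitrarily large times, then the flow on $S$ in
direction $\theta$ is ergodic.
\end{enumerate}

\begin{lemma}
\label{visits}
Let $V$ be a nonempty open subset of the $\SL_2(\R)$-orbit closure $\MMM$
of $Q$.  For all $\theta$ outside a set of dimension less than $1$, we
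have $g_tr_\theta Q\in V$ for arbitrarily large $t$.
\end{lemma}

\begin{proof}
The points of $\MMM$ whose $g_t$-orbit misses $V$ form a closed set, which
has measure zero by ergodicity.  Its image in the orbit closure of $S$ is
closed and has measure zero too.  Apply (C) to a nonzero function
$f\geq0$ with compact support disjoint from this image, and to
$\varepsilon=\frac12\int f\,d\nu$.  Outside the exceptional set,
$g_tr_\theta S$ visits the support of $f$ at arbitrarily large times.  The
preimage of this support in $\MMM$ is compact, so it is covered by
finitely many sets $g_sV$.
\end{proof}

\subsection{Construction of $Q_T$}
\label{sec:unfolding}

Let $T$ be an even table, and let $P=T/\Lambda$.  We glue the
\emph{sheets} $P\times\{g\}$, for $g\in G$, by identifying $(p,g)$ with
$(p,gs)$ whenever $p$ lies on a side whose reflection has linear part $s$.
With the charts $z\mapsto gz$ on the sheet $g$, this is a connected
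translation surface $S_T$.  A segment of direction $\theta$ in the sheet
$g$ has direction $g^{-1}\theta$ in the table.

The map $\iota(p,g)=(p,-g)$ is an involution with derivative $-1$.  We put
$Q_T=S_T/\iota$.  This is a half-translation surface with orientation
cover $S_T$, so it is not a translation surface.

The projection $S_T\to P\subset\R^2/\Lambda$ factors through $Q_T$.
Pulling back $\R^2\to\R^2/\Lambda$ gives an abelian cover of $Q_T$.  The
linear flows of this cover are the billiard flows of $T$, except in the
finitely many directions of the axes of $G$.  Hence, by Theorem
\ref{criterion}, \emph{if $Q_T$ has a null bigon then $\dim\NR(T)<1$.}

\subsection{Configurations}
\label{sec:configurations}

If the scatterers are replaced by points, the space of configurations is
connected, since the collisions have codimension two.  Any path in this
space becomes sparse when multiplied by a large constant.  Now suppose
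that each scatterer is star-shaped about its origin.  Multiplying a
configuration by $t\geq1$ amounts to shrinking the scatterers, so they
remain disjoint.  The space of configurations is therefore connected in
this case.  Applied to disks, this shows that the sparse configurations
form a connected set.

\section{Proof of Theorem \ref{criterion}}
\label{sec:criterion}

\subsection{Stability of bigons}

The action of $\GL_2^+(\R)$ takes null bigons to null bigons.  They also
persist under perturbation.

\begin{lemma}
\label{stability}
Suppose that $Q_0$ has a null bigon with one vertical and one horizontal
side.  There are $c>0$ and a neighborhood $V$ of $Q_0$ in its stratum with
the following property.  On every surface in $V$, each point of a set of
area at least $c$ is the initial point of a null bigon with one vertical
and one horizontal side, both of length in $[c,1/c]$.
\end{lemma}

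\begin{proof}
Extend the two sides a little beyond their final point, where they cross
transversally.  The extended segments stay at a positive distance from the
cone points.  Perturb the flat structure, and move the initial point
within a small fixed disk.  The vertical and horizontal segments issued
from the new point are $C^1$-close to the old ones.  So they cross near
the old final point, and the loop they form is freely homotopic to the old
loop.
\end{proof}

Any two distinct lines can be sent to the two axes by an element of
$\SL_2(\R)$.  This gives:

\begin{coro}
\label{open}
The surfaces which have a null bigon form an open $\GL_2^+(\R)$-invariant
subset of the stratum.  In particular, if some surface in the orbit
closure of $Q$ has a null bigon, so does $Q$.
\end{coro}

\subsection{Recurrence}

Suppose that $Q$ has a null bigon.  On a translation surface, homologous
segments with the same endpoints are parallel.  So $Q$ is not a
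translation surface, and $S$ is connected.

Choose $Q_0\in\SL_2(\R)Q$ on which the bigon has a vertical and a
horizontal side.  Take $c$ and $V$ from Lemma \ref{stability}, with $V$
relatively compact.  By Lemma \ref{visits}, for all $\theta$ outside a set
of dimension less than $1$ there are times $t_n\to\infty$ such that
$g_{t_n}r_\theta Q\in V$.  Fix such a $\theta$.  By (D), the flow on $S$
in direction $\theta$ is ergodic.

Let $\widetilde Q$ be an abelian cover of $Q$, and let $\phi_t$ be its
linear flow in direction $\theta$, acting on the corresponding cover
$\widetilde S$ of $S$.  We say that a point of $\widetilde S$
\emph{escapes} if its trajectory leaves every compact set as
$t\to+\infty$.  This property depends only on the projection of the point
to $S$, and is invariant under the flow.

Pull back to $Q$ the bigons which Lemma \ref{stability} provides on
$g_{t_n}r_\theta Q$.  Each now has one side in direction $\theta$, of
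length at least $ce^{t_n}$, and another side of length at most
$e^{-t_n}/c$.  The initial vectors of the long sides fill a set
$B_n\subset S$ of area at least $c$.  A null bigon lifts to a bigon in
$\widetilde Q$.  So every trajectory of $\widetilde Q$ which starts above
$B_n$ comes within $e^{-t_n}/c$ of its starting point at some time
$t\geq ce^{t_n}$.

The set $\limsup B_n$ has area at least $c$, and the points above it do
not escape.  By ergodicity, almost no point of $\widetilde S$ escapes.

Let $\mu$ be the area on $\widetilde S$, and suppose that $W$ is a
wandering set for $\phi_1$.  For every compact set $F$,
\[
\sum_{n\geq0}\mu\bigl(W\cap\phi_{-n}F\bigr)
=\sum_{n\geq0}\mu\bigl(\phi_nW\cap F\bigr)\leq\mu(F)<\infty .
\]
Hence almost every point of $W$ escapes, and $\mu(W)=0$.  So $\phi_1$ is
conservative.  The recurrence theorem, applied to a countable basis of
open sets, proves the first point of Theorem \ref{criterion}.

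\subsection{The converse}

Suppose that a regular trajectory of the maximal abelian cover is
recurrent.  If it is not closed, it meets a short transversal through its
initial point at a second point, and forms a bigon with this transversal.
If it is closed, it lies in a cylinder of the cover.  A slightly tilted
segment going once around this cylinder then forms a bigon with a
transversal.  In both cases the bigon projects to a null bigon of $Q$.
This proves the second point. \qed

\section{Proof of Theorem \ref{right-angled}}
\label{sec:right-angled}

\subsection{U-turns}

\begin{defi}
Let $C$ be a horizontal cylinder of $Q$.  A \emph{U-turn} for $C$ is a
closed vertical segment $\gamma_0$, possibly reduced to a point, which
avoids $C$ and the cone points, and whose two prolongations enter $C$ at
once, through the same boundary component of $C$.
\end{defi}

\begin{lemma}
\label{u-turn}
Let $\gamma_0$ be a U-turn for $C$.  If $\gamma_0$ is a point, then $Q$
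has a null bigon.  In any case, the surface obtained by stretching $C$
vertically by a large enough factor has a null bigon.
\end{lemma}

\begin{proof}
Let $d$ be the length of $\gamma_0$, and let $\ell$ and $h$ be the
circumference and the height of $C$.  Develop the surface along the
vertical line containing $\gamma_0$, so that
$\gamma_0=\{0\}\times[-d/2,d/2]$ (see figure \ref{fig:u-turn}).  Each of
the two strips $d/2<|y|<d/2+h$ covers $C$.  For some $\eta>0$, the
rectangle $(-\eta,\eta)\times[-d/2,d/2]$ is immersed and has no cone
point.  Stretching $C$ does not change $d$, $\ell$ or $\eta$.

Put $b=(d+h)/2$.  Let $\gamma$ be the segment from $(0,-b)$ to $(0,b)$,
and let $\gamma'$ be the segment from $(-\ell,-b)$ to $(\ell,b)$.  The
part of $\gamma'$ with $|y|\leq d/2$ satisfies $|x|\leq\ell d/(d+h)$.  It
lies in the rectangle if $d=0$, or if $h$ is large.  In these cases
$\gamma'$ is a segment of the surface which avoids the cone points.  It
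has the same endpoints as $\gamma$, because translation by $(\ell,0)$ is a
deck transformation of both strips.  So $(\gamma,\gamma')$ is a bigon.

Let $\alpha_-$ be the horizontal segment from $(-\ell,-b)$ to $(0,-b)$,
and $\alpha_+$ the one from $(0,b)$ to $(\ell,b)$.  The two triangles
between $\gamma$ and $\gamma'$ lie in the developed region.  Hence
$\gamma'-\gamma$ is homologous to $\alpha_-+\alpha_+$.  Both $\alpha_-$
and $\alpha_+$ go once around the middle leaf of $C$.  The same boundary
component of $C$ is at the top of the lower strip and at the bottom of the
upper strip.  So the two charts of $C$ differ by a half-turn, and
$\alpha_+=-\alpha_-$.
\end{proof}

\begin{figure}[ht]
\centering
\begin{tikzpicture}
  \fill[black!10] (-2.4,0.3) rectangle (2.4,2.3);
  \fill[black!10] (-2.4,-2.3) rectangle (2.4,-0.3);
  \foreach \y in {-2.3,-0.3,0.3,2.3} \draw (-2.4,\y) -- (2.4,\y);
  \draw[thick,blue] (0,-1.3) -- (0,1.3);
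  \draw[thick,red] (-1.8,-1.3) -- (1.8,1.3);
  \draw[dashed,->] (-1.8,-1.3) -- node[below] {$\alpha_-$} (0,-1.3);
  \draw[dashed,->] (0,1.3) -- node[above] {$\alpha_+$} (1.8,1.3);
  \node[left] at (0,0.85) {$\gamma$};
  \node at (1.6,0.7) {$\gamma'$};
  \node at (-2,1.9) {$C$};
  \node at (2,-1.9) {$C$};
  \begin{scope}[xshift=4.6cm,yshift=-1.5cm]
    \fill[black!10] (0,0) rectangle (2,2.4);
    \fill[black!45] (-0.5,-0.3) rectangle (0,2.9);
    \fill[black!45] (2,-0.3) rectangle (2.5,2.9);
    \fill[black!45] (0.5,2.4) rectangle (1.5,2.9);
    \draw[thick,blue] (1,0.4) -- (1,2.4);
    \draw[thick,red] (1,0.4) -- (2,0.9) -- (0,1.9) -- (1,2.4)
      -- (2,1.9) -- (0,0.9) -- (1,0.4);
    \fill (1,0.4) circle (1.5pt);
  \end{scope}
\end{tikzpicture}
\caption{Left: the null bigon of a U-turn.  Right: the same bigon in a
right-angled table, where the two halves of $\gamma'$ are mirror images.}
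\label{fig:u-turn}
\end{figure}

\subsection{Right-angled tables}

\begin{proof}[Proof of Theorem \ref{right-angled}]
Here $G$ has order $4$, and $Q_T$ is the double of $P$: two copies of $P$
glued along their boundaries.  Its cone points are the vertices, with
angle $3\pi$ or $\pi$.  Let $s$ be a side which does not border a
corridor.  We may assume that $s$ is horizontal.

Consider a horizontal line of the torus $\R^2/\Lambda$ which meets no
vertex.  If it misses the scatterers, it is not dense, so it is closed.
Otherwise it meets them at arbitrarily large positive and negative times,
and they cut it into bounded \emph{chords} joining two vertical sides.
The two copies of a chord form a closed geodesic of $Q_T$.  Thus $Q_T$ is
a finite union of closures of horizontal cylinders.  Each cylinder is made
either of lines missing the scatterers, or of doubled chords.

Let $C$ be the cylinder adjacent to $s$ in the first copy of $P$.  Since
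$s$ does not border a corridor, $C$ is made of doubled chords.  So $C$ is
a rectangle doubled along its vertical sides, and $s$ lies in one of the
two horizontal sides of this rectangle.  Points close to $s$ in either
copy of $P$ therefore belong to $C$, and lie near the same boundary
component.  The two copies are glued along $s$, so the midpoint of $s$ is
a U-turn for $C$.  By Lemma \ref{u-turn}, $Q_T$ has a null bigon, and
$\dim\NR(T)<1$ by \S\ref{sec:unfolding}.

In the first two cases listed in the theorem, there is an axis to which no
corridor is parallel.  In the third, some scatterer has a concave corner.
The lines running close to one side of this corner hit the other side.
\end{proof}

\begin{proof}[Proof of Corollary \ref{one-scatterer}]
By Theorem \ref{right-angled}, we may assume that the scatterer is a
rectangle whose vertical sides border corridors.  Then $\Lambda$ contains
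a vertical vector.  Diagonal linear maps preserve the billiard
trajectories of right-angled tables, so we may assume that
$\Lambda=(1,\tau)\Z+(0,1)\Z$.  The rectangle has width less than $1$
because there is a vertical corridor, and height less than $1$ because the
scatterers are disjoint.  For these tables, recurrence in almost every
direction is the theorem of Fr\k{a}czek and Hubert \cite{FrHu}.
\end{proof}

\section{Proof of Theorem \ref{typical}}
\label{sec:typical}

\subsection{Independent cylinders}

We call a cylinder \emph{independent} if its modulus is not a rational
linear combination of the moduli of the other cylinders parallel to it.

\begin{lemma}
\label{independent}
Let $Q$ be a compact half-translation surface which is not a translation
surface.  If $Q$ has an independent cylinder, it has a null bigon.
\end{lemma}

\begin{proof}
Rotate $Q$ so that the independent cylinder $C$ is horizontal.  Its lifts
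$C_1$ and $C_2=\iota C_1$ lie in the connected surface $S$.  A regular
trajectory of $S$ in a minimal direction crosses each of them infinitely
often.  So at some moment it leaves $C_1$ and next enters $C_2$, meeting
neither in between.  As $\iota$ reverses directions, the projection of
this trajectory to $Q$ leaves $C$ and comes back through the same boundary
component.  Apply to $Q$ the horizontal shear which makes the trajectory
vertical.  The moduli are unchanged, and $C$ now has a U-turn.

Let $\MMM$ be the $\GL_2^+(\R)$-orbit closure of $Q$.  For $z=u+iv$ with
$v>-1$, let $Q_z$ be obtained by applying $\mat{1}{u}{0}{1+v}$ to $C$
alone.  We claim that $Q_z\in\MMM$.

Let $m_1,\dots,m_r$ be the moduli of the horizontal cylinders, $m_1$ being
that of $C$.  The shear in (B) twists these cylinders by
$t(m_1,\dots,m_r)\in\R^r/\Z^r$ turns.  No integer relation among the $m_i$
involves $m_1$.  By Kronecker's theorem, the closure of this line contains
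the circle $\R/\Z\times\{0\}$.  Hence $Q_z\in\MMM$ for real $z$.

The period coordinates of $Q_z$ are complex affine functions of $z$.  By
(A), near any point of the half-plane $v>-1$, the set $\{z:Q_z\in\MMM\}$
is either finite or a full neighborhood.  It contains $\R$, so it is the
whole half-plane.  This proves the claim.

By Lemma \ref{u-turn}, $Q_{iv}$ has a null bigon for large $v$.  We
conclude by Corollary \ref{open}.
\end{proof}

\begin{remk}
\label{remk:aligned}
Lemma \ref{independent} applies to any even table.  In particular, a
right-angled table whose sides all border corridors still satisfies
$\dim\NR(T)<1$ if one of its cylinders of doubled chords is independent.
\end{remk}

\subsection{A sparse configuration}

\begin{lemma}
\label{sparse}
Under the hypothesis of Theorem \ref{typical}, there is a sparse
configuration for which $Q_T$ has an independent cylinder.
\end{lemma}

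\begin{proof}
Choose $x_1,\dots,x_k$ so that the disks enclosing the polygons $O_j+x_j$
are disjoint.  Let $K$ be the countable field generated by the coordinates
of the vertices of these polygons and by the entries of the elements of
$G$.  Choose $\lambda$ and $w$ close to $(R,0)$ and $(0,R)$, with $R$
large, so that their four coordinates are algebraically independent over
$K$.  We write $K(\lambda)$ for the field generated over $K$ by the
coordinates of $\lambda$.

The configuration is sparse.  Its \emph{rows}
\[
\bigcup_{j}\,(O_j+x_j)+\Z\lambda+qw,\qquad q\in\Z,
\]
are separated by maximal open strips parallel to $\lambda$.  These strips
project to a single annulus $\Sigma\subset P$.  Each boundary line of a
strip passes through a vertex where the angle of the table exceeds $\pi$.
Such a vertex gives cone points, so the copy of $\Sigma$ in the sheet $g$
is a cylinder of $S_T$, with direction $g\lambda$.

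The slope of $\lambda$ is not in $K$, so $g\lambda$ is parallel to
$\lambda$ only for $g=\pm1$.  The two corresponding copies of $\Sigma$
project to one cylinder $C$ of $Q_T$.  Its modulus is
\[
m(C)=\frac{\lambda\wedge w-\lambda\wedge(e-e')}{|\lambda|^2},
\]
where $e,e'\in K^2$ are extreme vertices of a row.  Thus
$m(C)\notin K(\lambda)$.  It is enough to show that every other cylinder
$C'$ parallel to $\lambda$ has its modulus in $K(\lambda)$.

Take a path in $S_T$ which is closed, or which joins two preimages of
vertices.  Slide each point where it changes sheet along the corresponding
side to a vertex.  This shows that its holonomy vector has the form
\begin{equation}
\label{holonomy}
a+A\lambda+Bw,\qquad B=\sum\pm g,
\end{equation}
where $a\in K^2$ and $A$, $B$ are matrices over $K$.  The sum has one term
for each crossing of a copy of $\Sigma$.  In this term, $g$ is the sheet
of the crossing, and the sign is $+$ if the crossing goes from row $q$ to
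row $q+1$.

Apply this to a closed geodesic of $C'$, lifted to $S_T$ with direction
$\lambda$.  Its holonomy satisfies $(a+A\lambda+Bw)\wedge\lambda=0$.  By
algebraic independence, this is a polynomial identity in $\lambda$ and
$w$.  Its bilinear part $Bw\wedge\lambda$ vanishes identically, so $B=0$.

Let $n$ be the unit normal to $\lambda$ with $n\cdot w>0$.  In the sheet
$g$ the geodesic has direction $g^{-1}\lambda$ in the table.  The sign of
a crossing in this sheet is therefore the sign of
$n\cdot g^{-1}\lambda=\lambda\cdot gn$, and
\[
0=\lambda\cdot Bn=\sum|\lambda\cdot gn| .
\]
Each crossing contributes a positive term, so there is no crossing.  A
geodesic which enters a copy of $\Sigma$ either crosses it or is parallel
to it, and in the second case it projects into $C$.  Hence the lifts of
$C'$ are disjoint from all the copies of $\Sigma$.

Let $\xi$ be the holonomy of the core of $C'$, and $\xi'$ that of a saddle
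connection going across $C'$.  By \eqref{holonomy}, both lie in
$K(\lambda)^2$.  So $m(C')=|\xi\wedge\xi'|/|\xi|^2$ lies in $K(\lambda)$.
\end{proof}

\subsection{From one configuration to almost all}

Let $\ZZZ$ be the set of configurations in $\XXX$ for which $Q_T$ has no
null bigon.  By \S\ref{sec:unfolding}, $\dim\NR(T)<1$ outside $\ZZZ$.

The surfaces $Q_T$ all lie in one stratum, and their period coordinates
are locally affine functions of the configuration.  By Corollary
\ref{open}, the surfaces without a null bigon form a closed invariant
subset of this stratum.  By (A), $\ZZZ$ is closed and is locally a finite
union of affine subspaces.

It follows that the interior of $\ZZZ$ is closed in $\XXX$.  Indeed, near
a limit of interior points, one of these finitely many subspaces must be
the whole space.  Since $\XXX$ is connected, either $\ZZZ=\XXX$ or $\ZZZ$
has empty interior.  Lemmas \ref{independent} and \ref{sparse} exclude the
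first case.  So all the subspaces are proper, and Theorem \ref{typical} is
proved. \qed

\begin{thebibliography}{MiWr}

\bibitem[AAE]{AAE} H. Al-Saqban, P. Apisa, A. Erchenko, O. Khalil,
S. Mirzadeh, C. Uyanik, \textit{Exceptional directions for the
Teichm\"uller geodesic flow and Hausdorff dimension}, J. Eur. Math. Soc.
23 (2021), 1423--1476.

\bibitem[AvHu]{AvHu} A. Avila, P. Hubert, \textit{Recurrence for the
wind-tree model}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020),
1--11.

\bibitem[ChEs]{ChEs} J. Chaika, A. Eskin, \textit{Every flat surface is
Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9
(2015), 1--23.

\bibitem[Co]{Co} J.-P. Conze, \textit{Sur un crit\`ere de r\'ecurrence en
dimension 2 pour les marches stationnaires, applications}, Ergodic Theory
Dynam. Systems 19 (1999), 1233--1245.

\bibitem[CoGu]{CoGu} J.-P. Conze, E. Gutkin, \textit{On recurrence and
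ergodicity for geodesic flows on non-compact periodic polygonal surfaces},
Ergodic Theory Dynam. Systems 32 (2012), 491--515.

\bibitem[DHL]{DHL} V. Delecroix, P. Hubert, S. Leli\`evre,
\textit{Diffusion for the periodic wind-tree model}, Ann. Sci. \'Ec. Norm.
Sup\'er. 47 (2014), 1085--1110.

\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani, A. Mohammadi,
\textit{Isolation, equidistribution, and orbit closures for the
$\SL(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015), 673--721.

\bibitem[Erg]{Erg} \textit{Ergodicity for infinite abelian covers of
half-translation surfaces}, preprint, arXiv:2612.22452.

\bibitem[EsMi]{EsMi} A. Eskin, M. Mirzakhani, \textit{Invariant and
stationary measures for the $\SL(2,\R)$ action on moduli space}, Publ.
Math. IH\'ES 127 (2018), 95--324.

\bibitem[FrHu]{FrHu} K. Fr\k{a}czek, P. Hubert, \textit{Recurrence and
non-ergodicity in generalized wind-tree models}, Math. Nachr. 291 (2018),
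1686--1711.

\bibitem[HLT]{HLT} P. Hubert, S. Leli\`evre, S. Troubetzkoy, \textit{The
Ehrenfest wind-tree model: periodic directions, recurrence, diffusion},
J. Reine Angew. Math. 656 (2011), 223--244.

\bibitem[Lo]{Lo} H. A. Lorentz, \textit{The motion of electrons in
metallic bodies}, Proc. Amsterdam Acad. 7 (1905), 438--453.

\bibitem[Ma]{Ma} H. Masur, \textit{Hausdorff dimension of the set of
nonergodic foliations of a quadratic differential}, Duke Math. J. 66
(1992), 387--442.

\bibitem[MaTa]{MaTa} H. Masur, S. Tabachnikov, \textit{Rational billiards
and flat structures}, Handbook of dynamical systems, Vol. 1A,
North-Holland, 2002, 1015--1089.

\bibitem[MiWr]{MiWr} M. Mirzakhani, A. Wright, \textit{Full-rank affine
invariant submanifolds}, Duke Math. J. 167 (2018), 1--40.

\bibitem[Orb]{Orb} \textit{Billiards and orbit closures for rational
polygons with holes and barriers}, preprint, arXiv:2612.44746.

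\bibitem[Pa]{Pa} A. Pardo, \textit{Counting problem on wind-tree models},
Geom. Topol. 22 (2018), 1483--1536.

\bibitem[Sc]{Sc} K. Schmidt, \textit{On joint recurrence}, C. R. Acad.
Sci. Paris S\'er. I Math. 327 (1998), 837--842.

\bibitem[Wr]{Wr} A. Wright, \textit{Cylinder deformations in orbit
closures of translation surfaces}, Geom. Topol. 19 (2015), 413--438.

\bibitem[Zo]{Zo} A. Zorich, \textit{Flat surfaces}, Frontiers in number
theory, physics, and geometry I, Springer, 2006, 437--583.

\end{thebibliography}
\end{document}
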